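\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Negative curvature with concave boundary]
{Negative curvature with concave boundary\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact manifold of dimension at least two, with finitely many
open balls removed, carries a metric with negative curvature operator and strictly
concave boundary. The metric on the original boundary can be prescribed.
Up to the removed balls, this extends a theorem of Hass from dimension three to all
dimensions. It follows that, in dimensions at least four, every finitely presented
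group, including the trivial one, is the fundamental group of a compact negatively
curved manifold with concave boundary.
\end{abstract}

\maketitle

Let $M$ be a compact connected surface of negative curvature. If $\p M$ has negative
geodesic curvature, then $\chi(M)<0$ by the Gauss-Bonnet formula, and $\pi_1(M)$ is
infinite. The last conclusion also holds in any dimension if the curvature is
constant and the boundary is concave. Otherwise the compact universal cover would
immerse isometrically in hyperbolic space, and its boundary would be convex at a point
farthest from the origin.

To fix terms, let $(M^n,g)$ be a compact Riemannian manifold and let $\nu$ be the
outward unit normal to $\p M$. We call $\p M$ \emph{strictly convex} if
$\langle \nabla_X\nu,X\rangle>0$ for all nonzero $X$ tangent to $\p M$, and
\emph{strictly concave} if the opposite strict inequality holds. A \emph{convex ball}
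is a smoothly embedded closed $n$-ball in the interior of $M$ with strictly convex
boundary. Deleting its interior creates a strictly concave boundary component.
We view the curvature operator as a quadratic form $\cR_g$ on bivectors, with
$\cR_g(X\wedge Y)=\sec(X,Y)\,|X\wedge Y|_g^2$, and write $\cR_g<\sigma$ if all of its
eigenvalues are less than $\sigma$. Thus $\cR_g<0$ implies negative sectional curvature.

By Gromov's $h$-principle \cite{Gromov69}, any compact connected manifold with nonempty
boundary has a negatively curved metric if no boundary condition is imposed. If the
boundary is required to be convex, the manifold must be aspherical. For concave
boundaries, the obvious examples are complements of convex sets in closed negatively
curved manifolds, and their fundamental groups are large.

\vspace{.2cm}

\noindent {\bf Question 1}.
{\sl Does a metric of negative sectional curvature with concave boundary restrict the
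fundamental group of a compact manifold? In particular, can such a manifold be simply
connected?}

\vspace{.2cm}

In dimension three the answer has been known since 1994.

\begin{thm}[Hass \cite{Hass94}]\label{thm-Hass}
Every compact connected $3$-manifold with nonempty boundary has a metric of negative
sectional curvature with concave boundary.
\end{thm}

Hass's construction relies on hyperbolic structures on $3$-manifolds. To our knowledge,
Question 1 has remained open in every dimension $n\ge4$. Recent higher dimensional
constructions, such as Yuan's \cite{Yuan25}, do not give concave boundaries.

A related problem is to prescribe the boundary metric. Shi, Wang and Wei \cite{SWW22}
proved that every boundary metric has an extension with positive scalar curvature.
Wang and Zhu \cite{WZ26} studied extensions with negative curvature. They constructed
extensions with convex boundary on a class of aspherical manifolds, and found an
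obstruction in general.

\begin{thm}[Wang-Zhu \cite{WZ26}]\label{thm-WZ}
No flat metric on the boundary of $(S^1\times D^2)\#(S^2\times S^1)$ extends to a
metric of nonpositive sectional curvature.
\end{thm}

We show that, in all dimensions, neither the topology nor the boundary metric is an
obstruction once finitely many balls are removed.

\begin{thm}\label{thm-main}
Let $M^n$, $n\ge2$, be a compact manifold, with or without boundary, and let $\gamma$
be a Riemannian metric on $\p M$. There are disjoint closed balls $B_1,\dots,B_k$ in
the interior of $M$ and a metric $g$ on $M'=M\setminus\bigcup_i\operatorname{int}B_i$
such that $\cR_g<0$, every component of $\p M'$ is strictly concave, and $g$ induces
$\gamma$ on $\p M$.
\end{thm}

For $n\ge4$, every finitely presented group is the fundamental group of a closed
$n$-manifold $M$, and $\pi_1(M')=\pi_1(M)$. So Theorem \ref{thm-main} settles
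Question 1: there is no restriction, and $M=S^n$ gives simply connected examples.
By Theorem \ref{thm-WZ}, the balls cannot in general be omitted when $\gamma$ is
prescribed. We do not know whether they can be omitted for $n\ge4$ when $\p M$ is
nonempty and $\gamma$ is left free; see Question 2 below.

Theorem \ref{thm-main} follows from an approximation theorem. It says that the
positive curvature of an arbitrary metric can be confined to small disjoint convex
balls by a $C^1$-small change.

\begin{thm}\label{thm-approx}
Let $(M^n,g_0)$, $n\ge2$, be a compact Riemannian manifold and let $\sigma\in\R$.
If $\p M\ne\emptyset$, assume that $\cR_{g_0}<\sigma$ at the points of $\p M$.
For every $\eta>0$ there are a smooth metric $g$ on $M$ and finitely many disjoint
convex balls in $(M,g)$ such that
\begin{enumerate}
\item[(i)] $\cR_g<\sigma$ outside the interiors of the balls;
\item[(ii)] $\|g-g_0\|_{C^1}<\eta$, and $g=g_0$ near $\p M$;
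\item[(iii)] the diameter of each ball and the total volume of the balls, measured by
$g_0$, are less than $\eta$.
\end{enumerate}
\end{thm}

This may be compared with Lohkamp's theorem \cite{Lohkamp95} that metrics of negative
Ricci curvature are $C^0$-dense in dimensions $n\ge3$. Our proof is self-contained.
It adds rapidly oscillating terms at successively finer scales, a device that goes
back to Nash \cite{Nash54}. As in Hass's work, positive curvature is first concentrated
along sets of codimension two. For $n\ge4$ such sets tend to cross each other, and
their union is then not convex. The main point is to avoid these crossings.

\begin{proof}[Proof of Theorem \ref{thm-main}, assuming Theorem \ref{thm-approx}]
Choose a metric $g_0$ on $M$ which equals $dr^2+e^{2\lambda r}\gamma$ near
$\p M=\{r=0\}$, where $r\ge0$ is a collar coordinate. Along $\p M$, the eigenvalues of
$\cR_{g_0}$ are $-\lambda^2$ and the numbers $\mu-\lambda^2$, where $\mu$ is an
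eigenvalue of $\cR_\gamma$. For large $\lambda>0$ these are negative. The principal
curvatures of $\p M$ with respect to $\nu=-\p_r$ equal $-\lambda$. Now apply Theorem
\ref{thm-approx} with $\sigma=0$ and delete the interiors of the balls.
\end{proof}

We next describe the linear problem behind Theorem \ref{thm-approx}. In local
coordinates, identify a bivector $\omega=\sum_{i<j}\omega^{ij}\p_i\wedge\p_j$ with the
skew-symmetric matrix $(\omega^{ij})$. Let $\omega^i\in\R^n$ be its $i$-th row, and let
$|\cdot|$ denote Euclidean norms. The coordinate formula for the curvature tensor gives
\begin{equation}\label{eq-curv}
\cR_g(\omega)-\sigma|\omega|_g^2
=-\frac12\sum_{i,j,k,l}\p_k\p_l g_{ij}\,\omega^{ik}\omega^{jl}+P(g,\p g)(\omega),
\end{equation}
where the quadratic form $P$ depends smoothly on $g$ and its first derivatives.
For $u=(u_1,\dots,u_n)$ define
\[
Q[u](\omega)=\sum_{i=1}^n D^2u_i(\omega^i,\omega^i).
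\]
Adding $2\sum_i u_i\,dx_i^2$ to $g$ changes the second order term in \eqref{eq-curv}
by $-Q[u]$. Since $\omega^{ii}=0$, no derivative of $u_i$ with respect to $x_i$ occurs
in $Q[u]$.

Let $T^n=(\R/\Z)^n$. A \emph{box} in a product of circles is a product of closed arcs,
none of which is a point or a whole circle.

\begin{prop}\label{prop-linear}
For every $n\ge1$ and $\delta>0$ there are a smooth map $u:T^n\to\R^n$ and finitely
many disjoint boxes in $T^n$, of total volume less than $\delta$, such that $Q[u]$ is
positive definite outside the interiors of the boxes.
\end{prop}

\begin{proof}
We argue by induction on $n$. For $n=1$ there are no nonzero bivectors, and no boxes
are needed. Let $n\ge2$ and $m=n-1$. Write $x=(x_1,\dots,x_m)$ and $z=x_n$. Let
$\omega'=(\omega^{ij})_{i,j\le m}$, and call $\omega$ \emph{vertical} if $\omega'=0$.
We work on
\[
X=(\R/L\Z)^m\times\R/\Z,
\]
where $L$ is a large multiple of $4$. It suffices to find $u$ and the boxes on $X$,
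with the boxes filling a fraction less than $\delta$ of the volume. Indeed, one can
then pull everything back by the covering $T^n\to X$, $p\mapsto Lp$.

\vspace{.2cm}

\emph{Step 1.} We construct a first family of boxes and a map $u$ such that $Q[u]$ is
positive on vertical bivectors outside the boxes, and on all bivectors along their
boundaries. The following data are chosen independently of $L$.

Let $D_a\subset T^m$, $1\le a\le 2^m$, be the products of the arcs $[0,\frac34]$ and
$[\frac12,\frac54]$. Their interiors cover $T^m$. Let $\{\phi_a\}$ be a smooth
partition of unity subordinate to these interiors. Let $q_a$ be a smooth function on
$T^m$ whose Hessian is positive definite on $D_a$.

Let $J=[\frac13,\frac23]+\Z$. Choose smooth $1$-periodic functions $v$ and $w$ on $\R$
with
\[
v''=1\ \text{ on } J,\qquad w''=1\ \text{ outside the interior of } J.
\]

Choose disjoint closed intervals $S_0,\dots,S_m\subset(0,1)$. Choose pairwise disjoint
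closed intervals $I_{ja}\subset S_j$, for $0\le j\le m$ and $1\le a\le 2^m$, whose
lengths add up to less than $\delta/2$. Choose smooth functions on $\R/\Z$ as follows.
\begin{itemize}
\item For $1\le j\le m$, $\theta_j=1$ near $S_j$, and $\theta_j=0$ near $S_i$ for
$i\ne j$.
\item For all $j$, $\zeta_a=1$ near $I_{ja}$, and $\zeta_a=0$ near $I_{ja'}$ for
$a'\ne a$.
\item For $1\le j\le m$ and $z\in[0,1]$, $F_{ja}(z)=\frac12z^2$ to the left of
$I_{ja}$, and $F_{ja}(z)=\frac12(z-1)^2$ to the right of $I_{ja}$.
\end{itemize}
Then $\beta_{ja}=1-F_{ja}''$ vanishes outside the interior of $I_{ja}$. Note also that
\begin{equation}\label{eq-indep}
F_{ja}(z)\ \text{ is independent of $a$ when } z\notin S_j .
\end{equation}

The first family of boxes consists of the components of the sets
\[
H_{ja}=\{x\in LD_a : x_j\in J\}\times I_{ja},\qquad 1\le j\le m .
\]
These components are boxes because the arcs defining $LD_a$ have integer endpoints.
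They are disjoint and fill a fraction less than $\delta/2$ of $X$. Let $K\subset X$ be
the complement of their interiors. We will also use the sets
$H_{0a}=LD_a\times I_{0a}\subset K$, which are not removed. Define $f:X\to\R^n$ by
\begin{align*}
f_j&=\sum_a\phi_a(x/L)\,F_{ja}(z),\qquad 1\le j\le m,\\
f_n&=\sum_{j=1}^m\sum_a\phi_a(x/L)\,\beta_{ja}(z)\,w(x_j).
\end{align*}
The terms of $Q[f](\omega)$ in which no derivative falls on $\phi_a$ add up to
\[
\sum_{j=1}^m\sum_a\phi_a(x/L)\,\bigl[1+\beta_{ja}(z)\,(w''(x_j)-1)\bigr]\,
(\omega^{jn})^2 .
\]
The product $\phi_a\beta_{ja}(w''-1)$ vanishes outside the interior of $H_{ja}$.
Therefore, on $K$,
\begin{equation}\label{eq-f}
Q[f](\omega)=|\omega^n|^2+E(\omega),\qquad |E(\omega)|\le CL^{-1}|\omega|^2 .
\end{equation}
Throughout Step 1, $C$ and $c$ denote positive constants independent of $L$. Near a
point with $z\in S_j$, the functions $f_i$ with $i\ne j,n$ depend on $z$ only, by
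\eqref{eq-indep}, so they do not contribute to $E$. Also $f_n=0$ near points with
$z\in S_0$. Hence
\begin{equation}\label{eq-E}
\begin{aligned}
|E(\omega)|&\le CL^{-1}\bigl(|\omega^j|^2+|\omega^n|^2\bigr)
&&\text{if } z\in S_j,\ 1\le j\le m,\\
E(\omega)&=0&&\text{if } z\in S_0 .
\end{aligned}
\end{equation}

Now put
\[
b=\sum_{j=1}^m\theta_j(z)\,v(x_j)+\sum_a\zeta_a(z)\,q_a(x/L),\qquad
u=f+\kappa\,(b,\dots,b,0),
\]
where $\kappa>0$ is fixed, independently of $L$, so that $\kappa|\p_z^2b|\le\frac12$.
If $\omega$ is vertical, then $|\omega|^2=2|\omega^n|^2$, and \eqref{eq-f} gives
\begin{equation}\label{eq-vertical}
Q[u](\omega)=(1+\kappa\,\p_z^2b)\,|\omega^n|^2+E(\omega)\ge\tfrac14|\omega^n|^2
\quad\text{on } K
\end{equation}
for large $L$.

Next let $\omega$ be arbitrary, and consider a point of $\p H_{ja}$ with $j\ge1$. Near
this point $b=v(x_j)+q_a(x/L)$. By \eqref{eq-f} and \eqref{eq-E},
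\[
Q[u](\omega)\ge|\omega^n|^2+\kappa\sum_{i=1}^m(\omega^{ij})^2
+\frac{c\kappa}{L^2}|\omega'|^2-\frac CL\bigl(|\omega^j|^2+|\omega^n|^2\bigr).
\]
Since $|\omega^j|^2\le\sum_{i\le m}(\omega^{ij})^2+|\omega^n|^2$, the first two terms
absorb the last one for large $L$, and
\begin{equation}\label{eq-boundary}
Q[u](\omega)\ge\tfrac12|\omega^n|^2+c\kappa L^{-2}|\omega'|^2 .
\end{equation}
Inequality \eqref{eq-boundary} also holds on $H_{0a}$, because $E=0$ there and
$b=q_a(x/L)$ nearby. We now fix $L$.

\vspace{.2cm}

\emph{Step 2.} We treat the remaining bivectors at a much finer scale. Let $Y$ be the
union of all $H_{ja}$, $0\le j\le m$. It meets every circle $\{x\}\times\R/\Z$, because
the $D_a$ cover $T^m$. Let $A$ be the compact set of points of $K$ at which $Q[u]$ is
not positive definite. By \eqref{eq-boundary}, $A\cap Y=\emptyset$. Choose a smooth
function $\chi:X\to[0,1]$ with $\chi=1$ on $A$ and $\supp\chi\cap Y=\emptyset$.

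By the induction hypothesis there are $u':T^m\to\R^m$, a constant $c_1>0$, and disjoint
boxes in $T^m$ of total volume less than $\delta/2$, outside whose interiors
$Q[u'](\omega')\ge c_1|\omega'|^2$. By \eqref{eq-vertical} and compactness, for large
$\Lambda$ the form $Q[u](\omega)+\Lambda c_1\chi|\omega'|^2$ is positive definite on
$A$. It is clearly positive definite on $K\setminus A$. Fix such a $\Lambda$. As $K$ is
compact, there is $c_2>0$ with
\begin{equation}\label{eq-Lambda}
Q[u](\omega)+\Lambda c_1\chi\,|\omega'|^2\ge c_2|\omega|^2\quad\text{on } K .
\end{equation}
Let $\e$ be the reciprocal of a large integer, and set
$\tilde u=u+\Lambda\e^2\chi\cdot(u'(x/\e),0)$. Then, uniformly on $X$,
\begin{equation}\label{eq-tilde-u}
Q[\tilde u](\omega)=Q[u](\omega)+\Lambda\chi\,Q[u']\big|_{x/\e}(\omega')
+O(\e)|\omega|^2 .
\end{equation}

The boxes in $T^m$ lift, under the covering $x\mapsto x/\e$, to disjoint boxes
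$\Pi\subset(\R/L\Z)^m$ of diameter $O(\e)$. For each $\Pi$ consider the compact sets
\begin{align*}
Z_\Pi&=\{z : \Pi\times\{z\}\text{ meets }\supp\chi\},\\
W_\Pi&=\{z : \Pi\times\{z\}\text{ meets } Y\}.
\end{align*}
They are disjoint for small $\e$, and $W_\Pi\ne\emptyset$. So $Z_\Pi$ is covered by the
interiors of finitely many disjoint closed arcs which miss $W_\Pi$. The products of
$\Pi$ with these arcs, taken over all $\Pi$, form the second family of boxes. They are
disjoint from each other and from the first family, and they fill a fraction less than
$\delta/2$ of $X$.

Suppose $(x,z)\in K$ is not in the interior of a box of the second family. Then either
$\chi(x,z)=0$, or $x$ is not in the interior of any $\Pi$. In both cases
\eqref{eq-Lambda} and \eqref{eq-tilde-u} give
$Q[\tilde u](\omega)\ge(c_2-O(\e))|\omega|^2$. For small $\e$, the map $\tilde u$ and
the two families of boxes have the required properties.
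\end{proof}

We now transplant Proposition \ref{prop-linear} to a manifold, one chart at a time.

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Let $G\subset M$ be compact. We say that a metric $g$ and a finite family $\mathcal B$
of disjoint convex balls in $(M,g)$ are \emph{adapted to $G$} if $\cR_g<\sigma$ on the
boundary of each ball and at every point of $G$ outside the balls.

\vspace{.2cm}

\emph{Claim. Let $(g,\mathcal B)$ be adapted to $G$, and let $G'$ be a compact subset
of a coordinate domain $U\subset\operatorname{int}M$. Then there is a pair
$(\tilde g,\tilde{\mathcal B})$ adapted to $G\cup G'$, with
$\tilde{\mathcal B}\supset\mathcal B$, such that $\tilde g-g$ has compact support in
$U$. The $C^1$ norm of $\tilde g-g$, the diameters of the new balls, and their total
volume can be made arbitrarily small.}

\vspace{.2cm}

The Claim implies the theorem. Indeed, $(g_0,\emptyset)$ is adapted to a closed collar
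of $\p M$, or to the empty set if $M$ is closed. Cover the rest of $M$ by finitely many
compact subsets of interior coordinate domains, and apply the Claim to each in turn.

To prove the Claim, let $M_1$ be the complement of the interiors of the balls in
$\mathcal B$. The compact set
\[
M_1\cap\Bigl(G\cup G'\cup\bigcup_{B\in\mathcal B}\p B\Bigr)
\]
lies in the open set $U\cup\{\cR_g<\sigma\}$. Let $N$ be a compact neighborhood of it in
$M_1$ which lies in the same open set. The points of $N$ at which $\cR_g<\sigma$ fails
form a compact subset $A$ of $U$, disjoint from the balls in $\mathcal B$. Choose a
smooth function $\chi:M\to[0,1]$ which equals $1$ on $A$ and whose support is a compact
subset of $U$ disjoint from these balls.

Given $\delta>0$, take $u$ and the boxes from Proposition \ref{prop-linear}. Since the
boxes are compact and disjoint, we can enlarge them slightly to disjoint smooth convex
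bodies whose boundaries have positive principal curvatures, still of total volume less
than $\delta$. Outside the interiors of these bodies $Q[u](\omega)\ge c|\omega|^2$ for
some $c>0$. Lift $u$ and the bodies periodically to $\R^n$. We call the images of the
lifted bodies under multiplication by $\e>0$ the \emph{$\e$-bodies}. Here and below $U$
is identified with an open subset of $\R^n$, with coordinates $x=(x_1,\dots,x_n)$.

Fix $\Lambda$ so large that the form
\begin{equation}\label{eq-negative}
\cR_g(\omega)-\sigma|\omega|_g^2-\Lambda c\chi\,|\omega|^2
\end{equation}
is negative definite on $A$. It is then uniformly negative definite on $N$. Set
\[
\tilde g=g+2\Lambda\e^2\chi\sum_{i=1}^n u_i(x/\e)\,dx_i^2 .
\]
We have $\|\tilde g-g\|_{C^1}=O(\e)$, so $\tilde g$ is a metric for small $\e$. By
\eqref{eq-curv},
\begin{equation}\label{eq-tilde-g}
\cR_{\tilde g}(\omega)-\sigma|\omega|_{\tilde g}^2
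=\cR_g(\omega)-\sigma|\omega|_g^2-\Lambda\chi\,Q[u]\big|_{x/\e}(\omega)
+O(\e)|\omega|_g^2 .
\end{equation}

Let $\tilde{\mathcal B}$ consist of $\mathcal B$ and of those $\e$-bodies which meet
$(G\cup G')\cap\supp\chi$. This compact set misses the old balls and lies in the
interior of $N\cap U$ as a subset of $M$. So, for small $\e$, the new balls lie in
$N\cap U$ and miss the old ones. Their diameters are $O(\e)$. Their total volume is at
most $C\delta$ for small $\e$, where $C$ depends only on $g_0$, the chart and
$\supp\chi$.

The old balls remain convex, since $\tilde g=g$ near them. The boundaries of the new
balls have Euclidean principal curvatures at least $c'/\e$, with $c'>0$ independent of
$\e$. The metrics $\tilde g$ are uniformly equivalent to the Euclidean metric near
$\supp\chi$, and their Christoffel symbols stay bounded as $\e\to0$. Hence the new balls
are convex balls in $(M,\tilde g)$ for small $\e$.

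Finally, let $p$ be a point on the boundary of a ball of $\tilde{\mathcal B}$, or a
point of $G\cup G'$ outside these balls. Then $p\in N$. If $\chi(p)\ne0$, then $p$ is
not in the interior of any $\e$-body. In the first case this holds because the
$\e$-bodies are disjoint, and in the second case by the choice of
$\tilde{\mathcal B}$. Thus, whatever the value of $\chi(p)$, the right side of
\eqref{eq-tilde-g} at $p$ is at most \eqref{eq-negative} plus $O(\e)|\omega|_g^2$.
For small $\e$, independent of $p$, this gives $\cR_{\tilde g}<\sigma$ at $p$.
Choosing first $\delta$ and then $\e$ small proves the Claim.
\end{proof}

Replacing $u$ by $-u$ in this proof shows that Theorem \ref{thm-approx} also holds with
$\cR>\sigma$ in place of $\cR<\sigma$, in both the hypothesis and the conclusion.

\vspace{.2cm}

We end with what is left unresolved. For a compact connected manifold $M^n$, let $k(M)$
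be the least $k$ such that $M$ with $k$ open balls removed has a metric of negative
sectional curvature with strictly concave boundary. Theorem \ref{thm-main} shows that
\[
k(M)<\infty .
\]
Every $k\ge k(M)$ is then possible, since one may remove further small geodesic balls.
The Gauss-Bonnet formula gives $k(S^2)=3$, and Theorem \ref{thm-Hass} gives $k(S^3)=1$.
Our construction uses a large number of balls, and we have not been able to merge them
while keeping the boundary concave.

\vspace{.2cm}

\noindent {\bf Question 2}.
{\sl If $n\ge4$ and $\p M\ne\emptyset$, is $k(M)=0$? In particular, does the $n$-ball
have a negatively curved metric with strictly concave boundary?}

\end{document}
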